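\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\dem}{\noindent{\sl Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\ZM}{\mathbb Z}
\newcommand{\QM}{\mathbb Q}
\newcommand{\CM}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Kt}{\widetilde K}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\VC}{\mathcal V}
\newcommand{\GC}{\mathcal G}
\newcommand{\DC}{\mathcal D}
\newcommand{\EC}{\mathcal E}
\newcommand{\ag}{\mathfrak a}
\newcommand{\qg}{\mathfrak q}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rank}

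\title{Ideal Classes over all $\ZM_p$-extensions:\\
the weak Greenberg Conjecture for CM fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Greenberg conjectured that the unramified Iwasawa module $X$ over the compositum of all $\ZM_p$-extensions of a number field is pseudo-null. The weak form of the conjecture says that $X$, if non-zero, contains a non-zero pseudo-null submodule. We prove the weak form for every imaginary abelian field of degree at least $8$ and all but finitely many $p$. For cyclotomic fields whose conductor has at least four prime factors we prove it for every odd $p$. The main step holds for any CM field satisfying Leopoldt's conjecture at an odd prime $p$: the characteristic power series of $X$ does not vanish at the trivial character. It also gives a criterion for the full conjecture in terms of the cyclotomic $\ZM_p$-extension alone.
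\end{abstract}

\section{Introduction}

Fix an odd prime $p$ and a number field $K$. Write $\Kt$ for the compositum of the $\ZM_p$-extensions of $K$, and put $\Ga=\Gal(\Kt/K)$ and $\La=\ZM_p[[\Ga]]$. Let $X$ be the Galois group of the maximal unramified abelian pro-$p$-extension of $\Kt$. It is a finitely generated torsion $\La$-module (\cite{G73}). Greenberg's generalized conjecture (\cite{G01}, Conjecture 3.5) and its weak form (see \cite{Ng06}, \cite{Wi}, and \cite{Mu} for this wording) read:
\begin{itemize}
\item[(G)] $X$ is pseudo-null;
\item[(wG)] if $X\neq0$, then $X$ has a non-zero pseudo-null submodule.
\end{itemize}
For a real abelian field, (G) is the original conjecture of \cite{G76}. Belliard \cite{Be} proved, without the Main Conjecture, that $X$ then has the same Iwasawa invariants as the limit $\overline U_\infty/\overline C_\infty$ of units modulo circular units, and that their $\mu$ is zero. What remains is to know whether their $\lambda$ is zero too. For real abelian fields even (wG) is open.

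For imaginary fields the known results are criteria, to be checked for each pair $(K,p)$. Minardi \cite{Mi} proved (G) for imaginary quadratic fields of class number prime to $p$. Itoh \cite{It} and Fujii \cite{Fu} extended this to quartic abelian fields and to CM fields, when moreover $p$ splits completely, Leopoldt's conjecture holds, and all Iwasawa invariants of the real subfield vanish. McCallum \cite{Mc} and Sharifi \cite{Sh} gave criteria for $\QM(\mu_p)$, and Murakami \cite{Mu} gave one for (wG) over imaginary quadratic fields. For recent work on the two conjectures see Nguyen Quang Do \cite{Ng25} and Yanagisawa \cite{Y1}, \cite{Y2}. A hypothesis such as Fujii's asks that a $p$-adic regulator be as little divisible by $p$ as possible. For a fixed field this is a condition of Wieferich type, and nobody knows how to verify it for all large $p$.

Here we obtain results that need no such condition. Let $K$ be a CM field satisfying Leopoldt's conjecture at $p$; by \cite{Br} any imaginary abelian field will do. Our main result, theorem \ref{main}, is that \emph{the characteristic power series of $X$ does not vanish at the trivial character}. Nothing is assumed about the class number or about the decomposition of $p$. On the other hand, central extensions usually force the trivial character into the support of $X$, so that it must be carried by a pseudo-null submodule. In this way we prove (theorem \ref{weak} and corollary \ref{abelian}):
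\begin{quote}
\emph{If $K$ is imaginary abelian of degree at least $8$, then {\rm (wG)} holds for every odd $p$, except possibly when $p$ divides the class number of $K$ and the real subfield of $K$ has only one prime above $p$.}
\end{quote}
A second application (theorem \ref{cyc} and corollary \ref{circ}) concerns (G) itself. For instance, let $K$ be imaginary abelian and let $p$ be a large prime whose decomposition group contains complex conjugation. Then the finiteness of $\overline U_\infty/\overline C_\infty$ for the real subfield implies (G) for $K$. We do not prove (G) in general, and we prove nothing new about real fields.

The proof goes as follows. A hypersurface in the support of $X$ which passes through the trivial character must contain a whole subtorus, hence many characters $\chi$ of finite order. Approaching such a $\chi$ along an arc of the hypersurface produces a linear relation between logarithms of units in the field cut out by $\chi$. We choose the arc so that known transcendence results forbid the relation. Passing through subextensions of $\Kt$ in which fewer and fewer primes ramify is the idea of \cite{Mi}, \cite{It} and \cite{Fu}. Taking limits of cocycles along arcs is borrowed from the theory of cohomology jump loci (\cite{GL}, \cite{Li}). The rank estimate of Waldschmidt and Roy which we use has been applied to other regulators of Iwasawa theory by Maksoud \cite{Ma}.

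{\bf From now on $K$ is a CM field satisfying Leopoldt's conjecture at $p$.} We use the following notation.
\begin{itemize}
\item[] $K^+$ is the real subfield, $g=[K^+:\QM]$, and $j$ (or a bar) is complex conjugation.
\item[] $S$ and $S^+$ are the sets of primes above $p$ in $K$ and in $K^+$, and $d_u=[K^+_u:\QM_p]$ for $u\in S^+$. Unless another extension is named, \emph{split} and \emph{non-split} refer to $K/K^+$. Above each split $u$ we label the two primes $w_u$ and $\bar w_u$.
\item[] $D_v\subset\Ga$ is the decomposition group of $v\in S$.
\item[] $L$ is the extension of $\Kt$ with group $X$, and $\GC=\Gal(L/K)$.
\item[] $\ag$ is the augmentation ideal of $\La$. A \emph{divisor of $X$} is a prime element $f\in\La$ with $f\La\in\Supp X$. Thus (G) says that $X$ has no divisor.
\item[] We fix $K\subset\Qb\subset\CM_p$, and $\log$ is the $p$-adic logarithm with $\log p=0$. The letter $\si$ runs through the embeddings $K\to\Qb$. We put $\bar\si=\si j$, and write $\si\mid v$ if $\si$ induces $v$.
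\end{itemize}
Homomorphisms and cocycles on topological groups are continuous.

\section{Characters under Leopoldt's Conjecture}

Put $\VC=\Hom(\Ga,\CM_p)$. By class field theory any $\xi\in\VC$ is an additive character of the id\`ele class group, with local components $\xi_v\colon K_v^\times\to\CM_p$. For $v\in S$ there are unique $\xi_\si\in\CM_p$ such that
\begin{equation}\label{coord}
\xi_v(x)=\sum_{\si\mid v}\xi_\si\log\si(x)
\end{equation}
for all units $x$ of $K_v$. Because the class number is finite, the coordinates $(\xi_\si)$ determine $\xi$, and a family $(\xi_\si)$ occurs exactly when $\sum\xi_\si\log\si$ kills the global units. The real units have finite index, so this is the case if
$$\tau(\xi)=\xi_\si+\xi_{\bar\si}\quad\text{does not depend on }\si .$$
Such families form a space of dimension $g+1$. By Leopoldt's conjecture they give all of $\VC$.

Let $x_\si\in\VC$ have coordinates $1$ at $\si$, $-1$ at $\bar\si$ and $0$ elsewhere. For $u\in S^+$ let $F_u$ be the span of the $x_\si$ with $\si$ above $u$; its dimension is $d_u$. Let $\kappa\in\VC$ have coordinates $1$ above the non-split primes, $2$ above the $w_u$ and $0$ above the $\bar w_u$. For $A\subset S^+$ we put
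$$F_A=\bigoplus_{u\in A}F_u,\qquad H_A=\CM_p\kappa\oplus F_A ,$$
and for $v\in S$ we put $W_v=\{\xi\in\VC : \xi(D_v)=0\}$. Call a subspace of $\VC$ \emph{rational} if it is spanned by $\QM_p$-valued homomorphisms. The spaces $F_A$, $H_A$, $W_v$ and their intersections are rational.

\begin{lem}\label{local} Let $v\in S$ and $u\in S^+$.
\begin{enumerate}
\item If $v$ is split and $v\nmid u$, then $F_u\not\subset W_v$.
\item If $v$ is non-split, then {\rm(\ref{coord})} holds for all $x\in K_v^\times$. In particular $F_u\subset W_v$ if $v\nmid u$.
\item If $v\mid u$, then $H_{\{u\}}\cap W_v=0$.
\end{enumerate}
\end{lem}
\dem When $v$ is split, let $\pi\in K$ generate a positive power of $v$.

For 1, take $\xi=x_\si$ with $\si$ above $u$. Reciprocity gives $\xi_v(\pi)=-\log\si(\pi/\bar\pi)$. This is non-zero, because $\si(\pi/\bar\pi)$ is a $p$-adic unit and not a root of unity.

For 2 it suffices to see that $\xi_v(p)=0$. This is true for the cyclotomic character, whose local component is a multiple of $\log N_{K_v/\QM_p}$. It is also true if $\tau(\xi)=0$, since then $\xi\circ j=-\xi$ while $j$ fixes $v$. These characters span $\VC$.

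Assertion 3 is clear from the coordinates if $v$ is non-split. If $v$ is split, exchanging the two labels above $u$ does not change $H_{\{u\}}$, so we may assume $v=\bar w_u$. The elements of $H_{\{u\}}$ unramified at $v$ are then the multiples of $\kappa$. We have $\kappa_v(\pi)=-\log\beta$, where $\beta=\prod_\si\si(\pi)^{\kappa_\si}$ is a $p$-adic unit. Its complex absolute values are equal to $N_{K/\QM}(\pi)>1$, hence $\log\beta\neq0$. \qed

\begin{lem}\label{walls} Let $A\neq\emptyset$ and $v\in S$. Then $H_A\cap W_v$ has codimension at least $2$ in $H_A$, except in the following two cases.
\begin{enumerate}
\item[$(a)$] $v$ is non-split and not above $A$. Then $H_A\cap W_v=F_A$.
\item[$(b)$] $v=\bar w_u$ for a split $u\notin A$. Then $H_A\cap W_v$ is a hyperplane of $H_A$ which does not contain $F_A$.
\end{enumerate}
\end{lem}
\dem If $v\mid u\in A$, use 3 of lemma \ref{local} and $\dim H_{\{u\}}\geq2$. Case $(a)$ follows from 2 of that lemma, since $\kappa$ is ramified at $v$. If $v$ lies above a split $u\notin A$, then by 1 the restriction of $F_A$ to $D_v$ is the line of unramified homomorphisms. It remains to note that $\kappa$ is ramified at $w_u$ and unramified at $\bar w_u$. \qed

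\section{Background: power series and logarithms}

Regard $f\in\La$ as a measure on $\Ga$. For a character $\chi\colon\Ga\to\Qb^\times$ of finite order we define a formal power series on $\VC$ by
$$f_\chi(\xi)=\sum_{n\geq0}\frac1{n!}\int_\Ga\chi\,\xi^n\,df .$$
Its constant term is $\chi(f)$. We say that \emph{$f$ vanishes on} a subspace $W$ if $f_1|_W=0$, where $1$ is the trivial character.

For $W$ rational, let $\Ga_W$ be the quotient of $\Ga$ by the common kernel of the elements of $W$. It is $\ZM_p$-free of rank $\dim W$. Let $\widehat W$ be the group of its characters of finite order. A property holds for \emph{generic} $\chi\in\widehat W$ if there is a non-zero bounded $\CM_p$-valued measure $h$ on $\Ga_W$ such that the property holds whenever $\chi(h)\neq0$. Such $\chi$ always exist. Bounded measures form an integral domain, so finitely many generic properties can be imposed at once.

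We put $E(\chi)=\{v\in S:\chi(D_v)=1\}$. Taking for $h$ elements $\ga-1$ shows that, if $W\neq0$, a generic $\chi\in\widehat W$ is non-trivial and has $E(\chi)=\{v: W\subset W_v\}$.

\begin{lem}\label{generic} Let $W$ and $Y$ be subspaces of $\VC$, with $W$ rational.
\begin{enumerate}
\item If $f$ vanishes on $W$, then $\chi(f)=0$ for all $\chi\in\widehat W$.
\item If $f$ does not vanish on $W+Y$, then $f_\chi|_Y\neq0$ for generic $\chi\in\widehat W$.
\end{enumerate}
\end{lem}
\dem For $y\in Y$ and $n\geq0$ let $h_{y,n}$ be the image on $\Ga_W$ of the measure $y^nf$. For $w\in W$ we have formally
$$f_1(w+y)=\sum_{m,n}\frac1{m!\,n!}\int w^m\,dh_{y,n},\qquad f_\chi(y)=\sum_n\frac{\chi(h_{y,n})}{n!}.$$
In case 1 all moments of the image of $f$ on $\Ga_W$ vanish, so this image is zero. In case 2 some $h_{y,n}$ is non-zero, and we take it for $h$. \qed

An \emph{arc} in a subspace $P\subset\VC$ is a non-zero series $\xi(t)\in tP[[t]]$. We shall use two facts about arcs without further comment. First, if $P$ is a plane and $\chi(f)=0$, there is an arc in $P$ with $f_\chi(\xi(t))=0$, by the Newton--Puiseux theorem. Second, such an arc cannot lie in a line on which $f_\chi$ is not identically zero.

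Now let $\chi\neq1$ and let $M/K$ be the cyclic extension cut out by $\chi$. Each $v\in E(\chi)$ splits completely in $M$, and we choose a $K$-embedding $\iota_v\colon M\to K_v$. Let $U'_M$ be the group of elements of $M$ which are units outside the primes above $E(\chi)$, and put
$$\EC_\chi=\{\ep\in\Qb\otimes U'_M : s\ep=\chi(s)\ep\text{ for all }s\in\Gal(M/K)\}.$$
Galois groups act on the second factor only. Let $\EC^0_\chi\subset\EC_\chi$ be the subspace defined in the same way by the units of $M$. The Dirichlet--Herbrand theorem gives
$$\dim\EC^0_\chi=g,\qquad\dim\EC_\chi=g+\#E(\chi).$$
For $v\in E(\chi)$ and $\delta\in\Hom(D_v,\CM_p)$, composing $\iota_v$, the local Artin map and $\delta$ gives a $\Qb$-linear form $\langle\delta\rangle_v\colon\EC_\chi\to\CM_p$. If $\delta$ is unramified, this form kills $\EC^0_\chi$. We write $\langle\xi\rangle_v$ when $\delta$ is the restriction of $\xi\in\VC$. For $\si\mid v$ let $\log_\si\colon\EC_\chi\to\CM_p$ be induced by $\log\circ\,\si\circ\iota_v$. The equality
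\begin{equation}\label{forms}
\langle\xi\rangle_v=\sum_{\si\mid v}\xi_\si\log_\si
\end{equation}
always holds on $\EC_\chi^0$, and it holds on $\EC_\chi$ if $v$ is non-split.

We need two results from transcendence theory. The first is Brumer's \cite{Br}. The second is a case of corollary 1 of Roy \cite{Ro}, which extends Waldschmidt's theorem \cite{Wal}.

\begin{theo}\label{trans}\
\begin{enumerate}
\item The kernel of the $\Qb$-linear map $\log\colon\Qb\otimes\Qb^\times\to\CM_p$ is the line spanned by $1\otimes p$.
\item If the entries of an $m\times l$ matrix lie in the image of this map and are linearly independent over $\Qb$, then its rank is at least $ml/(m+l)$.
\end{enumerate}
\end{theo}

Let $K^{\rm gal}$ be the Galois closure of $K$. Extend each $\si$ to an automorphism $\tilde\si$ of $\Qb$. The character $\chi_\si(\ga)=\chi(\tilde\si^{-1}\ga\tilde\si)$ of $\Gal(\Qb/K^{\rm gal})$ does not depend on the extension. We call $\chi$ \emph{regular} if the $2g$ characters $\chi_\si$ are distinct and non-trivial.

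\begin{prop}\label{logs} Let $\chi\neq1$ and $l=g+\#E(\chi)$.
\begin{enumerate}
\item For $\si$ above $E(\chi)$, the form $\log_\si$ is non-zero on $\EC_\chi^0$.
\item Assume that $\chi$ is regular. Take $m$ combinations of the $\log_\si$, for $\si$ above $E(\chi)$, whose vectors of coefficients are algebraic and linearly independent. Then the $\CM_p$-span of these $m$ forms on $\EC_\chi$ has dimension at least $ml/(m+l)$.
\end{enumerate}
Moreover, if $A\neq\emptyset$, a generic $\chi\in\widehat{F_A}$ is regular.
\end{prop}
\dem Assertion 1 follows from 1 of theorem \ref{trans}.

The embedding $\si\iota_v$ maps $\EC_\chi$ injectively into the $\chi_\si$-eigenspace of $\Qb\otimes\Qb^\times$. For regular $\chi$, these eigenspaces and the line spanned by $1\otimes p$ are in direct sum. Hence, if $(\ep_i)$ is a basis of $\EC_\chi$, all the numbers $\log_\si(\ep_i)$ are linearly independent over $\Qb$. So are the $ml$ values of the given forms at the $\ep_i$, and 2 follows from 2 of theorem \ref{trans}.

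For the last claim we must check that the homomorphisms $\ga\mapsto\tilde\si^{-1}\ga\tilde\si$ from $\Gal(\Qb/K^{\rm gal})$ to $\Ga_{F_A}$ are distinct and non-trivial. Composed with $\xi\in F_A$, the one attached to $\si$ gives the id\`ele class character $\xi\circ\si^{-1}\circ N_{K^{\rm gal}/\si K}$. The coordinate of this character at an embedding $\theta$ of $K^{\rm gal}$ is $\xi_{\theta\si}$. Choose $\theta$ with $\theta\si$ above $A$, and take $\xi=x_{\theta\si}$. Then $\xi_{\theta\si}=1$, whereas $\xi_{\theta\si'}\neq1$ for $\si'\neq\si$. \qed

\section{From divisors to units}

We first attach a cocycle to a point of the support of $X$.

\begin{lem}\label{cocycle} Let $\qg\in\Supp X$ with $\ag\not\subset\qg$, and let $\Psi\colon\GC\to\Ga\to(\La/\qg)^\times$ be the natural character. There is a map $z\colon\GC\to\La/\qg$, continuous and non-zero on $X$, with $z(\ga\ga')=z(\ga)+\Psi(\ga)z(\ga')$. If $\ga$ and $\ga'$ lie in the same decomposition subgroup of $\GC$, then
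\begin{equation}\label{commute}
(\Psi(\ga)-1)\,z(\ga')=(\Psi(\ga')-1)\,z(\ga).
\end{equation}
\end{lem}
\dem By Nakayama's lemma $X/\qg X$ has positive rank over $\La/\qg$, so there is a non-zero $\La$-linear map $\varphi\colon X\to\La/\qg$. Choose $\ga_0$ with $\Psi(\ga_0)\neq1$ and put $z(\ga)=\varphi(\ga\ga_0\ga^{-1}\ga_0^{-1})$. This is a cocycle, and its restriction to $X$ is $(1-\Psi(\ga_0))\varphi\neq0$.

The commutators of a decomposition group lie both in $X$ and in the inertia group. They are trivial because $L/\Kt$ is unramified. So (\ref{commute}) is the equality $z(\ga\ga')=z(\ga'\ga)$. \qed

Say that an arc $\xi(t)$ is \emph{admissible for $\chi$} if its restriction to $D_v$ is non-zero for all $v\in E(\chi)$. Its \emph{direction} at such a $v$ is the first non-zero coefficient $\delta_v\in\Hom(D_v,\CM_p)$ of this restriction. Here is the first of three key lemmas.

\begin{lem}\label{key1} Let $f$ be a divisor of $X$ and $\chi$ a character of finite order. Let $\xi(t)$ be an arc admissible for $\chi$, with directions $\delta_v$, such that $f_\chi(\xi(t))=0$.
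\begin{enumerate}
\item If $\chi=1$, there is a plane $\Pi\subset\VC$ such that $\eta|_{D_v}\in\CM_p\delta_v$ for all $\eta\in\Pi$ and all $v\in S$.
\item If $\chi\neq1$, there are $c_v\in\CM_p$, for $v\in E(\chi)$, such that at least one $c_v\delta_v$ is ramified and
$$\sum_{v\in E(\chi)}c_v\langle\delta_v\rangle_v=0\quad\text{on }\EC_\chi .$$
\end{enumerate}
\end{lem}
\dem Put $\Psi=\chi\exp(\xi(t))\colon\Ga\to\CM_p[[t]]^\times$. Integrating each coefficient extends $\Psi$ to a ring homomorphism $\La\to\CM_p[[t]]$, which is continuous in each coefficient and kills $f$. Its kernel $\qg$ is therefore in $\Supp X$, and $\ag\not\subset\qg$ because $\xi(t)\neq0$. Lemma \ref{cocycle} provides a cocycle $z\colon\GC\to\CM_p[[t]]$.

The cocycles $z$ and $\Psi-1$ are independent over $\CM_p((t))$, since only the second vanishes on $X$. Let $\mathcal Z$ be the set of those of their $\CM_p((t))$-combinations which take values in $\CM_p[[t]]$. Evaluation at two suitable elements of $\GC$ embeds $\mathcal Z$ in $\CM_p[[t]]^2$, so $\mathcal Z$ is free of rank $2$. The map ``$t=0$'' has kernel $t\mathcal Z$. Its image $\Pi$ is thus a two-dimensional space of cocycles $\GC\to\CM_p(\chi)$.

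Let $\DC\subset\GC$ be a decomposition group above $v\in S$. By admissibility $\Psi-1$ is non-zero on $\DC$; let $t^m$ be the largest power of $t$ dividing all its values there. By (\ref{commute}), the restriction to $\DC$ of any element of $\mathcal Z$ lies in $\CM_p[[t]]\,t^{-m}(\Psi-1)$. Hence for $y\in\Pi$ we have
\begin{equation}\label{limit}
y|_\DC\in\CM_p\delta_v\ \text{ if }v\in E(\chi),\qquad y|_\DC\in\CM_p(\chi-1)\ \text{ if }v\notin E(\chi).
\end{equation}
If $\chi=1$, the elements of $\Pi$ are homomorphisms to a torsion-free group. They factor through $\Ga$, which proves 1.

Let $\chi\neq1$, with field $M$. The cocycles vanishing on $\Gal(L/M)$ come from a finite group, so they are the multiples of $\chi-1$. Take $y\in\Pi$ outside this line. On $\Gal(L/M)$ it is a non-zero homomorphism with $y(s\ga s^{-1})=\chi(s)y(\ga)$ for $s\in\GC$. View it as an id\`ele class character of $M$. It is unramified outside $p$. By (\ref{limit}) its components above $S\setminus E(\chi)$ are zero, and for $v\in E(\chi)$ its component at the prime given by $\iota_v$ has the form $c_v\delta_v$. The class number of $M$ is finite, so $y$ is ramified somewhere, and by equivariance some $c_v\delta_v$ is ramified. Finally, reciprocity gives, for $\ep\in U'_M$,
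$$0=\sum_{v\in E(\chi)}c_v\sum_{s\in\Gal(M/K)}\chi(s)\,\delta_v\bigl(\iota_v(s^{-1}\ep)\bigr).$$
Extend this by linearity. For $\ep\in\EC_\chi$ the inner sum is $[M:K]\langle\delta_v\rangle_v(\ep)$, which proves 2. \qed

We shall now show that a divisor of $X$ cannot vanish on any of the hyperplanes of lemma \ref{walls}.

\section{Hyperplanes attached to non-split primes}

The second key lemma deals with type $(a)$. Many primes may belong to $E(\chi)$ here, and theorem \ref{trans} gives only about half of the expected rank. We make up for this by choosing the direction of the arc at each prime within a plane.

\begin{lem}\label{key2} A divisor $f$ of $X$ does not vanish on $F_A$ for any $A\neq\emptyset$.
\end{lem}
\dem Suppose it does, and take $A$ maximal. Let $E$ be the set of non-split primes of $S$ which are not above $A$. By lemma \ref{local}, $F_A\subset W_v$ if and only if $v\in E$. So a generic $\chi\in\widehat{F_A}$ is regular and satisfies $E(\chi)=E$ and $\chi(f)=0$. If $E$ were empty, every arc would be admissible, and 2 of lemma \ref{key1} could not hold.

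Fix therefore $v_0\in E$, above $u_0$. By maximality $f$ does not vanish on $F_A+F_{u_0}$. By lemma \ref{generic} we can choose $\chi$ as above with, in addition, $f_\chi|_{F_{u_0}}\neq0$.

For each $v\in E$ choose one $\si\mid v$ and write $x_v=x_\si$. Let $P_v$ be the $\CM_p$-span of the two forms on $\EC_\chi$
$$\langle\kappa\rangle_v=\sum_{\si'\mid v}\log_{\si'},\qquad\langle x_v\rangle_v=\log_\si-\log_{\bar\si}.$$
Since $A\neq\emptyset$ we have $\#E<g$, so that $l=g+\#E>2\,\#E$. If $E'\subset E$ has $e\geq1$ elements, proposition \ref{logs} gives
$$\dim\sum_{v\in E'}P_v\ \geq\ \frac{2el}{2e+l}\ >\ e .$$
Rado's theorem \cite{Ra} says that one can pick linearly independent vectors, one from each member of a finite family of subspaces, provided any $k$ members span a space of dimension at least $k$. By the strict inequality above, it applies to the family $(P_v)_{v\in E}$ with $P_{v_0}$ counted twice. We get forms $\ell_v\in P_v$, for $v\neq v_0$, which together with $\langle\kappa\rangle_{v_0}$ and $\langle x_{v_0}\rangle_{v_0}$ are independent. Independence is a Zariski open condition, so we may assume that $\ell_v=\langle\kappa\rangle_v+y_v\langle x_v\rangle_v$ with $y_v\in\CM_p$.

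Put $a=\kappa+\sum_{v\neq v_0}y_vx_v$. The $\#E+1$ forms
\begin{equation}\label{indep}
\langle a\rangle_v\quad(v\in E),\qquad\langle b\rangle_{v_0}
\end{equation}
are independent for $b=x_{v_0}$, hence for $b$ in a dense Zariski open subset of $F_{u_0}$. Choose $b$ in this subset so that $f_\chi$ is not identically zero on $\CM_pb$.

Take an arc $\xi(t)=\alpha(t)a+\beta(t)b$ with $f_\chi(\xi(t))=0$. By the choice of $b$ we have $\alpha\neq0$. For $v\in E\setminus\{v_0\}$ we have $b\in W_v$, so the arc has a direction $\delta_v$, which is a non-zero multiple of $a|_{D_v}$. On $D_{v_0}$ the restrictions of $a$ and $b$ are independent, and $\delta_{v_0}$ is a non-trivial combination of them. Thus the arc is admissible, and by (\ref{indep}) the forms $\langle\delta_v\rangle_v$ are independent. This contradicts 2 of lemma \ref{key1}. \qed

\section{Hyperplanes attached to split primes}

The third key lemma deals with type $(b)$. This time we arrange for all directions but one to be unramified.

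\begin{lem}\label{key3} Let $A\neq\emptyset$ and let $u\notin A$ be split. A divisor $f$ of $X$ does not vanish on $H_A\cap W_{\bar w_u}$.
\end{lem}
\dem For the given $f$, take a counterexample $(A,u)$ with $A$ maximal. Put $v_0=\bar w_u$, $W=H_A\cap W_{v_0}$ and $E=\{v\in S:W\subset W_v\}$. Note that $W\neq0$ and $W\neq F_A$. By lemma \ref{walls}, every $v\in E$ has the form $\bar w_{u'}$ with $u'\notin A$, and satisfies $H_A\cap W_v=W$. Choose $a\in F_A\setminus W$. Its restriction to $D_v$ is non-zero and unramified for every $v\in E$.

Let $v\in E\setminus\{v_0\}$. The elements of $F_u$ are unramified at $v$, so there is a linear form $r_v$ on $F_u$ with $b|_{D_v}=r_v(b)\,a|_{D_v}$. We then have
$$H_{A\cup\{u\}}\cap W_v=W\oplus Y_v,\qquad\text{where }Y_v=\{b-r_v(b)a : b\in F_u\}.$$
By maximality of $A$, $f$ does not vanish on this space. Lemma \ref{generic} now gives a non-trivial $\chi\in\widehat W$ with $E(\chi)=E$, $\chi(f)=0$, and $f_\chi|_{Y_v}\neq0$ for all $v\in E\setminus\{v_0\}$.

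Choose $b\in F_u$ such that
\begin{itemize}
\item[$(i)$] for each $v\in E\setminus\{v_0\}$, $f_\chi$ is not identically zero on $\CM_p(b-r_v(b)a)$;
\item[$(ii)$] $\langle b\rangle_{v_0}$ is non-zero on $\EC^0_\chi$.
\end{itemize}
This is possible because each condition holds on a non-empty Zariski open subset of $F_u$. Indeed $(ii)$ holds for $b=x_\si$ with $\si\mid v_0$, by (\ref{forms}) and 1 of proposition \ref{logs}.

Take an arc in $\CM_pa\oplus\CM_pb$ on which $f_\chi$ is zero. By $(i)$ its restriction to $D_v$ is non-zero for $v\in E\setminus\{v_0\}$. The same holds at $v_0$, where $a$ is unramified and non-zero while $b$ is ramified. So 2 of lemma \ref{key1} applies. For $v\neq v_0$ the direction $\delta_v$ is unramified. Hence $c_{v_0}\delta_{v_0}$ is ramified: it is the restriction of $\alpha a+\beta b$ for some scalars with $\beta\neq0$. On $\EC^0_\chi$ the relation of lemma \ref{key1} then reduces to $\beta\langle b\rangle_{v_0}=0$, which contradicts $(ii)$. \qed

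We can now prove the main result.

\begin{theo}\label{main} Let $K$ be a CM field satisfying Leopoldt's conjecture at the odd prime $p$. Then no divisor of $X$ lies in $\ag$. In other words, the characteristic power series of $X$ does not vanish at the trivial character.
\end{theo}
\dem Suppose that a divisor $f$ lies in $\ag$, so that $f_1(0)=0$. Fix $u\in S^+$ and put $H=H_{\{u\}}$. For $v\in S$ define a cone $Z_v\subset H$ as follows. If $H\cap W_v$ has codimension at least $2$, let $Z_v=H\cap W_v$. Otherwise, by lemmas \ref{walls}, \ref{key2} and \ref{key3}, $H\cap W_v$ is a hyperplane on which $f_1$ has a non-zero homogeneous component. Let $Z_v$ be the zero set of this component in the hyperplane.

All the $Z_v$ have codimension at least $2$ in $H$, so some plane $P\subset H$ meets them only at $0$. Each $P\cap W_v$ is then either zero or a line on which $f_1$ is not identically zero. Therefore an arc in $P$ on which $f_1$ is zero is admissible for $\chi=1$. Let $\Pi$ be the plane given by 1 of lemma \ref{key1}, and let $\eta\in\Pi$.

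At a prime $v\nmid u$, the direction $\delta_v$ agrees on inertia with a multiple of $\kappa$, and so does $\eta$. If $v$ is non-split, the $\eta_\si$ with $\si\mid v$ are thus equal to each other, hence to $\tau(\eta)/2$. If $u'\neq u$ is split, $\eta_\si$ is $0$ above $\bar w_{u'}$, hence is $\tau(\eta)$ above $w_{u'}$. This shows that $\eta-\frac12\tau(\eta)\kappa\in F_u$, so that $\Pi\subset H$.

Now take $v\mid u$. By 3 of lemma \ref{local}, restriction to $D_v$ is injective on the plane $\Pi$. But its image lies in the line $\CM_p\delta_v$, a contradiction. \qed

\section{Two applications to Greenberg's conjectures}

Our first application is to (wG). We begin by showing that the trivial character is usually in the support of $X$. The construction is the classical one of central class fields (compare \cite{Fr}).

\begin{prop}\label{central} Let $n$ be the number of non-split primes in $S^+$. Then
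$$\rk_{\ZM_p}X/\ag X\ \geq\ \frac12\sum_{u\in S^+}d_u(g-d_u)-g+n .$$
The group $X/\ag X$ is infinite in each of the following two cases:
\begin{itemize}
\item[$(i)$] $\#S^+\geq3$ and $g\geq4$;
\item[$(ii)$] $\#S^+=2$ and both local degrees $d_u$ are at least $2$.
\end{itemize}
\end{prop}
\dem Let $\Omega$ be the $\QM_p$-space of alternating forms on $\Ga$ spanned by the $\eta\wedge\eta'$, where $\eta\in F_u$ and $\eta'\in F_{u'}$ are $\QM_p$-valued and $u\neq u'$. Its dimension is $\frac12\sum d_u(g-d_u)$. If $v$ is non-split, all these forms vanish on $D_v$, by 2 of lemma \ref{local}. Let $u$ be split. The forms vanish on the inertia group of $w_u$, which has rank $d_u$ and procyclic quotient in $D_{w_u}$. So vanishing on $D_{w_u}$ amounts to at most $d_u$ linear conditions. It implies vanishing on $D_{\bar w_u}$, because $j$ fixes the forms. Let $\Omega_0\subset\Omega$ be the subspace defined by these conditions.

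Let $K_S$ be the maximal extension of $K$ unramified outside $p$, with group $G_S$. Leopoldt's conjecture gives $H^2(G_S,\QM_p)=0$ (see \cite{NSW}, theorem 10.3.6). We can therefore choose continuous maps $z_\omega\colon G_S\to\QM_p$, linear in $\omega\in\Omega_0$, with
$$z_\omega(\ga\ga')=z_\omega(\ga)+z_\omega(\ga')+\omega(\ga,\ga').$$
On $\Gal(K_S/\Kt)$ the map $z_\omega$ is a homomorphism, invariant under conjugation by $G_S$. It sends the commutator of $\ga$ and $\ga'$ to $2\omega(\ga,\ga')$, so it is non-zero if $\omega\neq0$.

On a decomposition group of $G_S$ above $v\in S$ the map $z_\omega$ is also a homomorphism, which we view as a character of $K_v^\times$. The restriction of $z_\omega$ to $\Gal(K_S/\Kt)$ is unramified above $v$ as soon as this character kills the local units with trivial image in $\Ga$. By the description of $\VC$ in \S1, these units have $\ZM_p$-rank $0$ if $v$ is split, and $2d_u-(d_u+1)=d_u-1$ if $v\mid u$ is non-split. Altogether, at most $g-n$ linear conditions on $\Omega$ define a subspace which injects into $\Hom(X/\ag X,\QM_p)$. This is the inequality.

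In case $(i)$ we have $g-d_u\geq2$ for all $u$, and equality for all $u$ would force $g=3$. So the lower bound is positive. In case $(ii)$ write $S^+=\{u,u'\}$. The bound is $(d_u-1)(d_{u'}-1)-1+n$, which is positive if $n\geq1$. If $n=0$ we only need $\Omega_0\neq0$. Since $d_u,d_{u'}\geq2$, there are non-zero $\QM_p$-valued $\eta\in F_u\cap W_{w_{u'}}$ and $\eta'\in F_{u'}\cap W_{w_u}$, and $\eta\wedge\eta'$ lies in $\Omega_0$. \qed

We also need to descend to a single $\ZM_p$-extension $N/K$. Let $\La_N\simeq\ZM_p[[T]]$ be the corresponding quotient of $\La$. Let $X'(N)$ be the Galois group of the maximal unramified abelian pro-$p$-extension of $N$ in which all primes above $p$ split completely.

\begin{lem}\label{descent} Let $f$ be a divisor of $X$. There is a prime $\qg\neq(T)$ of height one in $\La_N$ which contains the image of $f$. For such a prime, either $\qg\in\Supp X'(N)$, or some $D_v$ has trivial image in $(\La_N/\qg)^\times$.
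\end{lem}
\dem The image of $f$ is not a unit, and by theorem \ref{main} it is not divisible by $T$. This gives $\qg$. Apply lemma \ref{cocycle} to the inverse image of $\qg$ in $\La$. The restriction of $z$ to $\Gal(L/N)$ is a non-zero equivariant homomorphism to $\La_N/\qg$. If no $D_v$ has trivial image, (\ref{commute}) shows that it kills all decomposition groups above $p$. It then induces a non-zero $\La_N$-linear map $X'(N)\to\La_N/\qg$. \qed

\begin{theo}\label{weak} Let $K$ be a CM field satisfying Leopoldt's conjecture at the odd prime $p$, and let $X^0$ be the maximal pseudo-null submodule of $X$.
\begin{enumerate}
\item The $\ZM_p$-modules $X^0/\ag X^0$ and $X/\ag X$ have the same rank. In cases $(i)$ and $(ii)$ of proposition \ref{central}, $X^0$ is infinite and {\rm(wG)} holds.
\item If $\#S^+=1$ and $p$ does not divide the class number of $K$, then {\rm(G)} holds.
\end{enumerate}
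\end{theo}
\dem The torsion module $X/X^0$ has no non-zero pseudo-null submodule, so its associated primes are generated by divisors of $X$. By theorem \ref{main} none of them lies in $\ag$. Hence $X^0$ and $X$ have the same localization at $\ag$, and 1 follows.

For 2, let $N$ be the $\ZM_p$-extension cut out by $\kappa$. Only one prime ramifies in $N/K$. Because the class number is prime to $p$, this prime is totally ramified and $X'(N)=0$ (\cite{Wa}, theorem 10.4). Suppose that $X$ has a divisor $f$, and take $\qg$ as in lemma \ref{descent}. Some $D_v$ has trivial image in $(\La_N/\qg)^\times$. Since $\qg\neq(T)$, $v$ is not the ramified prime, so $S=\{w_u,\bar w_u\}$ and $v=\bar w_u$.

By 3 of lemma \ref{local}, the image of $D_v$ is open in $\Gal(N/K)$. The domain $\La_N/\qg$ is therefore generated over $\ZM_p$ by a non-trivial root of unity of $p$-power order. Embedding it in $\CM_p$ we get a character $\chi\neq1$ of finite order with $\chi(f)=0$ and $E(\chi)=\{v\}$. Let $\si\mid v$ and take an arc in $\CM_p\kappa\oplus\CM_px_\si$ on which $f_\chi$ is zero. It is admissible, again by 3 of lemma \ref{local}. As $\kappa$ is unramified at $v$, 2 of lemma \ref{key1} says that $\log_\si$ kills $\EC^0_\chi$. This contradicts proposition \ref{logs}. \qed

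\begin{cor}\label{abelian} Let $K$ be an imaginary abelian field of degree at least $8$, and let $p$ be an odd prime. Then {\rm(wG)} holds, except possibly when $p$ divides the class number of $K$ and $K^+$ has only one prime above $p$. In particular it holds
\begin{enumerate}
\item for all but finitely many $p$;
\item for all odd $p$ unramified in $K^+$, if $K^+/\QM$ is not cyclic;
\item for all odd $p$, if $K$ is a cyclotomic field whose conductor has at least four distinct prime factors.
\end{enumerate}
\end{cor}
\dem Leopoldt's conjecture holds by \cite{Br}. We have $g\geq4$ and the $d_u$ are all equal, so $\#S^+\geq2$ puts us in case $(i)$ or $(ii)$ of proposition \ref{central}. The first statement thus follows from theorem \ref{weak}, and it implies 1 and 2. In 3, $\Gal(K^+/\QM)$ has $2$-rank at least $3$. The decomposition group of $p$ is a quotient of $\QM_p^\times$, so it has $2$-rank at most $2$, and $\#S^+\geq2$. \qed

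Our second application reduces (G) to a statement about the cyclotomic $\ZM_p$-extension $K_\infty/K$.

\begin{theo}\label{cyc} Let $K$ be a CM field satisfying Leopoldt's conjecture at the odd prime $p$. Assume that no prime above $p$ splits in $K_\infty/K$, and that the characteristic ideal of $X'(K_\infty)$ is generated by a power of $T$ (possibly $T^0$). Then {\rm(G)} holds.
\end{theo}
\dem If $X$ had a divisor, lemma \ref{descent} for $N=K_\infty$ would give a prime $\qg\neq(T)$. By hypothesis $\qg\notin\Supp X'(K_\infty)$. Every $D_v$ maps onto $\Gal(K_\infty/K)$, so its image modulo $\qg$ is non-trivial. Both alternatives of the lemma are thus excluded. \qed

\begin{cor}\label{circ} Let $K$ be imaginary abelian, let $p$ be odd and unramified in $K$, and let $r$ be the number of split primes in $S^+$. Assume that $\overline U_\infty/\overline C_\infty$ is finite for $K^+$ and that $\lambda^-(K_\infty/K)=r$. Then {\rm(G)} holds for $K$. The assumption on $\lambda^-$ is satisfied if $r=0$ and $p$ does not divide the relative class number of $K$.
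\end{cor}
\dem Let $X_\infty$ be the unramified Iwasawa module of $K_\infty$. Its plus part is finite by theorem 6.1 of \cite{Be}, and its minus part has $\mu=0$ by \cite{FW}. For $u$ split, the character $\sum_{\si\mid w_u}x_\si$ is a multiple of the cyclotomic one on each inertia group, so it becomes unramified over $K_\infty$. Hence $T^r$ divides the characteristic polynomial of $X_\infty^-$, and it is equal to it since $\lambda^-=r$. As $X'(K_\infty)$ is a quotient of $X_\infty$, theorem \ref{cyc} applies.

Finally let $r=0$, and consider the maximal abelian pro-$p$-extension of $K$ unramified over $K_\infty$. Its inertia groups are stable under $j$ and inject into $\Gal(K_\infty/K)$, so $j$ acts trivially on them. Thus $X_\infty^-/TX_\infty^-$ is the minus part of the $p$-class group of $K$, and Nakayama's lemma gives the last statement. \qed

\begin{itemize}
\item[] {\it Remark:} The method needs a character of finite order on the divisor, since that is where units appear. It does not exclude a divisor of $X$ passing through no such character, and this is why it stops short of (G) in general. It also leaves (wG) open when $K^+$ has a single prime above $p$ and $p$ divides the class number, for example for $\QM(\mu_p)$ with $p$ irregular.
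\end{itemize}

\begin{thebibliography}{NSW}
\bibitem[Be]{Be} J.-R. Belliard, \emph{Global units modulo circular units: descent without Iwasawa's Main Conjecture}, Canad. J. Math. \textbf{61} (2009).
\bibitem[Br]{Br} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967).
\bibitem[FW]{FW} B. Ferrero and L. C. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979).
\bibitem[Fr]{Fr} A. Fr\"ohlich, \emph{Central extensions, Galois groups, and ideal class groups of number fields}, Contemp. Math. \textbf{24}, 1983.
\bibitem[Fu]{Fu} S. Fujii, \emph{On Greenberg's generalized conjecture for CM-fields}, J. reine angew. Math. \textbf{731} (2017).
\bibitem[GL]{GL} M. Green and R. Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987).
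\bibitem[G73]{G73} R. Greenberg, \emph{The Iwasawa invariants of $\Gamma$-extensions of a fixed number field}, Amer. J. Math. \textbf{95} (1973).
\bibitem[G76]{G76} R. Greenberg, \emph{On the Iwasawa invariants of totally real number fields}, Amer. J. Math. \textbf{98} (1976).
\bibitem[G01]{G01} R. Greenberg, \emph{Iwasawa theory---past and present}, Adv. Stud. Pure Math. \textbf{30} (2001).
\bibitem[It]{It} T. Itoh, \emph{On multiple $\ZM_p$-extensions of imaginary abelian quartic fields}, J. Number Theory \textbf{131} (2011).
\bibitem[Li]{Li} A. Libgober, \emph{First order deformations for rank one local systems with a non-vanishing cohomology}, Topology Appl. \textbf{118} (2002).
\bibitem[Ma]{Ma} A. Maksoud, \emph{On the rank of Leopoldt's and Gross's regulator maps}, Doc. Math. \textbf{28} (2023).
\bibitem[Mc]{Mc} W. G. McCallum, \emph{Greenberg's conjecture and units in multiple $\ZM_p$-extensions}, Amer. J. Math. \textbf{123} (2001).
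\bibitem[Mi]{Mi} J. Minardi, \emph{Iwasawa modules for $\ZM_p^d$-extensions of algebraic number fields}, thesis, University of Washington, 1986.
\bibitem[Mu]{Mu} K. Murakami, \emph{Weak Greenberg's generalized conjecture for imaginary quadratic fields}, arXiv:2010.04988.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[Ng06]{Ng06} T. Nguyen Quang Do, \emph{Sur la conjecture faible de Greenberg dans le cas ab\'elien $p$-d\'ecompos\'e}, Int. J. Number Theory \textbf{2} (2006).
\bibitem[Ng25]{Ng25} T. Nguyen Quang Do, \emph{On Greenberg's generalized conjecture for families of number fields}, arXiv:2505.07529.
\bibitem[Ra]{Ra} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. Oxford \textbf{13} (1942).
\bibitem[Ro]{Ro} D. Roy, \emph{Matrices whose coefficients are linear forms in logarithms}, J. Number Theory \textbf{41} (1992).
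\bibitem[Sh]{Sh} R. Sharifi, \emph{On Galois groups of unramified pro-$p$ extensions}, Math. Ann. \textbf{342} (2008).
\bibitem[Wal]{Wal} M. Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. \textbf{63} (1981).
\bibitem[Wa]{Wa} L. C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.
\bibitem[Wi]{Wi} K. Wingberg, \emph{Free pro-$p$ extensions of number fields}, preprint.
\bibitem[Y1]{Y1} T. Yanagisawa, \emph{On finiteness properties of the unramified Iwasawa module of a $\ZM_p$-extension with restricted ramification}, arXiv:2606.22324.
\bibitem[Y2]{Y2} T. Yanagisawa, \emph{On pseudo-null Iwasawa modules, restricted ramification, and Non-freeness Conjecture over CM-fields}, arXiv:2611.34038.
\end{thebibliography}

\end{document}
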